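\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,cite,amsmath,amstext}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hK}{\widehat{\mathcal{K}}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\fg}{\mathfrak{g}}

\title{\textbf{Polarizable Hodge structures and algebraic subvarieties of compact K\"ahler manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
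\begin{document}
\maketitle

\begin{abstract}
The rational Hodge structures of a projective manifold are polarizable. We prove the converse: a compact K\"ahler manifold of dimension $n$ is projective as soon as $H^{2k}(X,\Q)$ is polarizable for one $k$ with $0<k<n$. We also show that every compact K\"ahler manifold carries a canonical space of holomorphic $2$-forms whose isotropic subvarieties are exactly the algebraic ones. In particular, whether a subvariety is algebraic depends only on its homology class.
\end{abstract}
\tableofcontents

\section{Introduction}

The cohomology groups of a compact K\"ahler manifold are rational Hodge structures. When the manifold is projective, an ample class polarizes them. This is the basic Hodge-theoretic difference between the two classes of manifolds, and Voisin used it to answer the Kodaira problem in the negative (ref. \cite{Voi04}).

Much less is known in the opposite direction. Kodaira's embedding theorem needs a rational class which is already known to be positive. An abstract polarization is only a bilinear form, with no relation to the cup product or to the K\"ahler cone. We study the following problem.

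\begin{problem}
\label{problem}
Let $X$ be a compact K\"ahler manifold.\\
$(i)$ If the Hodge structure $H^2(X,\Q)$ is polarizable, is $X$ projective?\\
$(ii)$ Does this Hodge structure tell which subvarieties of $X$ are algebraic?
\end{problem}

We first fix the terminology. Let $H$ be a rational Hodge structure of even weight, and let $\sC$ act on $H^{p,q}$ by $i^{p-q}$. A \emph{polarization} of $H$ is a rational symmetric bilinear form $Q$ such that $H^{p,q}$ is orthogonal to $H^{p',q'}$ unless $(p',q')=(q,p)$, and $Q(\sC u,\bar u)>0$ for $u\neq0$. Direct sums, substructures and quotients of polarizable Hodge structures are polarizable. An irreducible subvariety is \emph{algebraic} if it is Moishezon, i.e., bimeromorphic to a projective variety. A K\"ahler Moishezon manifold is projective (ref. \cite{Moi66}).

\begin{remark}
The prototypes for $(i)$ are Riemann's criterion for tori, which uses $H^1$, Kodaira's criterion for surfaces, and Huybrechts' criterion for hyperk\"ahler manifolds (ref. \cite{Huy99}). The last two rely on a canonical rational quadratic form on $H^2$, which a general K\"ahler manifold does not have. Other criteria were obtained by Oguiso--Peternell \cite{OP04} and Lin \cite{Lin20}, who assume a positive rational class, and by Claudon--H\"oring \cite{CH24} for morphisms. We know of no printed formulation of problem \ref{problem} in general, and of no earlier answer to it.
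\end{remark}

The closest general result is the following one, due to Kodaira for $Y=X$, and to Voisin and Campana for submanifolds.

\begin{theorem}
\label{known}
(ref. \cite{Kod54, Cam06}) Let $Y$ be a compact submanifold of a compact K\"ahler manifold $X$. If all holomorphic $2$-forms of $X$ vanish on $Y$, then $Y$ is projective.
\end{theorem}

This condition is far from necessary, as any projective surface with $p_g>0$ shows. We answer both parts of problem \ref{problem} by conditions which are necessary and sufficient.

\begin{theorem}
\label{main}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $0<k<n$. Then $X$ is projective if and only if the Hodge structure $H^{2k}(X,\Q)$ is polarizable.
\end{theorem}

For $(ii)$, observe that there is a smallest Hodge substructure $N\subset H^2(X,\Q)$ such that $H^2(X,\Q)/N$ is polarizable. Indeed, if $N_1$ and $N_2$ have polarizable quotients, the quotient by $N_1\cap N_2$ embeds in their direct sum. We put
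$$\mathcal{N}(X):=N^{2,0}\subset H^0(X,\Omega_X^2).$$

\begin{theorem}
\label{subvariety}
Let $X$ be a compact K\"ahler manifold. An irreducible analytic subvariety $Y\subset X$ is algebraic if and only if every form in $\mathcal{N}(X)$ restricts to zero on the regular part of $Y$.
\end{theorem}

Thus algebraicity is a first order differential condition, which can be checked on any small open piece of $Y$. In particular, a non-projective compact K\"ahler manifold has a nonzero holomorphic $2$-form which vanishes on all its algebraic subvarieties. The condition is also cohomological, and this gives our first corollary.

\begin{corollary}
\label{homology}
Let $Z, Z'$ be effective $d$-cycles on a compact K\"ahler manifold $X$ with the same class in $H_{2d}(X,\Q)$. If all components of $Z$ are algebraic, then so are all components of $Z'$.
\end{corollary}

Recall that a manifold in the Fujiki class $\mathcal{C}$ also has a Hodge decomposition.

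\begin{corollary}
\label{fujiki}
A compact complex manifold $X$ in the Fujiki class $\mathcal{C}$ is Moishezon if and only if $H^2(X,\Q)$ is polarizable.
\end{corollary}

\begin{remark}
Odd degrees cannot be used in theorem \ref{main}, since a non-projective K3 surface has no odd cohomology. Nor is it enough that the simple constituents of $H^2(X,\Q)$ be polarizable. If $X$ is a K3 surface of algebraic dimension one and $f$ is the class of an elliptic fibre, all graded pieces of the filtration $0\subset\Q f\subset f^{\perp}\subset H^2(X,\Q)$ are polarizable.
\end{remark}

The proofs use an enlargement of the K\"ahler cone. Consider the real vector space
$$W=H^{1,1}(X,\R)\oplus\big\{\{\sigma-\bar\sigma\}\ \big|\ \sigma\in H^0(X,\Omega^2_X)\big\}\subset H^2(X,\C).$$
Note the minus sign: $W$ is a real form of $H^2(X,\C)$, but in general it is not $H^2(X,\R)$. Its elements are represented by forms $x=\alpha+\sigma-\bar\sigma$, with $\alpha$ a closed real $(1,1)$-form and $\sigma$ a holomorphic $2$-form. We call these forms \emph{admissible}. We say that $x$ is \emph{positive} if $x(v,J\bar v)>0$ for every nonzero $v\in T_X\otimes_{\R}\C$, where $J$ is the complex structure. Let $\hK=\hK(X)\subset W$ be the set of classes of positive admissible forms. Its intersection with $H^{1,1}(X,\R)$ is the K\"ahler cone.

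\begin{theorem}
\label{cone}
Let $X$ be a compact K\"ahler manifold. Then $\hK$ is a connected component of the set $\mathcal{P}$ of classes $\xi\in W$ such that $\int_V\xi^{\dim V}>0$ for every irreducible subvariety $V\subset X$ of positive dimension.
\end{theorem}

The polynomials defining $\mathcal{P}$ are invariant under the Hodge group of $H^2(X,\Q)$. Hence a real form of this group preserves the convex cone $\hK$, although it does not preserve $H^{1,1}$ in general. A polarization forces this real form to be bounded. Averaging then gives an invariant point of $\hK$, and such a point is a real combination of rational $(1,1)$-classes. The link between polarizations and compactness of a twisted real form goes back to Deligne \cite{Del72}.

The key step in theorem \ref{cone} comes from the work of Chiose \cite{Chi16} and Xiao \cite{Xia15} on transcendental Morse inequalities. By a lemma of Lamari \cite{Lam99}, the existence of a positive current can be tested against Gauduchon metrics. Their idea is to put the test metric itself on the right-hand side of a Monge--Amp\`ere equation. We carry this out for the Pfaffian $x^n$ of an admissible form, and we use Popovici's Cauchy--Schwarz version of the final estimate \cite{Pop16}. The induction on subvarieties follows Demailly--P\u{a}un \cite{DP04}, whose theorem is the case $\sigma=0$. The gluing of local regularizations follows B\l ocki--Ko\l odziej \cite{BK07} and Chen \cite{Che21}.

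\begin{remark}
The Chiose--Xiao method was recently used by Tosatti \cite{Tos26} to prove the transcendental Morse inequality on K\"ahler manifolds, and by Fu--Li--Zhang--Zhang \cite{FLZZ26} to get numerical criteria for Hessian type equations. Equations with positive forms as coefficients were studied by Fang--Ma \cite{FM24}. We do not use these results. In our equation, the coefficients $\sigma^j\wedge\bar\sigma^j$ occur with alternating signs.
\end{remark}

Section 2 collects the linear algebra and the analytic lemmas. In section 3 we prove theorem \ref{cone}, and then theorems \ref{main} and \ref{subvariety} with their corollaries. Three of the lemmas, which adapt known arguments to admissible forms, are proved in the appendix.

\section{Preliminaries}

Unless otherwise stated, $X$ is a connected compact K\"ahler manifold of dimension $n\geq1$, and $\omega$ is a K\"ahler form on it. We write $T_\C=T_X\otimes_\R\C$.

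For a complex form or class $\varphi$, put $\tau\varphi=\overline{\sC\varphi}$. The map $\tau$ is an antilinear involution, it is multiplicative, and it is the usual conjugation in bidegree $(p,p)$. We call $\varphi$ \emph{q-real} if $\tau\varphi=\varphi$. Products of q-real forms are q-real, and their $(p,p)$-components are real. The q-real $2$-forms are the forms $\alpha+\sigma-\bar\sigma$, with $\alpha$ real of type $(1,1)$ and $\sigma$ of type $(2,0)$. The space $W$ is the fixed space of $\tau$ in $H^2(X,\C)$. By the $\partial\bar\partial$-lemma, two admissible forms in the same class differ by $\ddb u$ for a real function $u$.

The antilinear map $\sj v=J\bar v$ of $T_\C$ satisfies $\sj^2=-1$. So $T_\C$ is a quaternionic vector space, and the following linear algebra is that of Alesker--Verbitsky \cite{AV06}. For a complex $2$-form $x$, put
$$h_x(v,w)=x(v,\sj w).$$
The form $x$ is q-real exactly when $x(\sj v,\sj w)=\overline{x(v,w)}$. In this case $h_x$ is hermitian, $h_x(\sj v,\sj w)=\overline{h_x(v,w)}$ and $h_x(v,\sj v)=0$. We write $x>0$ or $x\geq0$ if $h_x$ has this property.

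For real $(1,1)$-forms this is the usual positivity. The $(1,1)$-part of a positive form is positive, as one sees by restricting $h_x$ to $T^{1,0}$. Differentials of holomorphic maps commute with $\sj$. Hence pull-backs preserve the condition $x\geq0$, and restrictions to submanifolds preserve $x>0$.

For $x>0$ and a complex $2$-form $y$, we put $\Lambda_xy=n\,y\wedge x^{n-1}/x^n$.

\begin{lemma}
\label{linear}
Let $x>0$ and $y$ be q-real $2$-forms at a point. There is an $h_x$-orthonormal basis $v_1,\sj v_1,\dots,v_n,\sj v_n$ of $T_\C$, with dual basis $e_1,f_1,\dots,e_n,f_n$, such that
$$x=\sum e_a\wedge f_a,\qquad y=\sum\lambda_a\,e_a\wedge f_a,\qquad \lambda_a\in\R.$$
Moreover $x^n$ is a positive volume form, and
$$\frac{y^n}{x^n}=\prod\lambda_a,\qquad \Big(\frac{y^n}{x^n}\Big)^2=\det(h_x^{-1}h_y),\qquad \Lambda_xy=\sum\lambda_a.$$
If $y\geq0$, then $y\leq(\Lambda_xy)\,x$.
\end{lemma}

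\begin{proof}
The $h_x$-selfadjoint endomorphism representing $h_y$ commutes with $\sj$. Its eigenspaces are therefore $\sj$-stable, and this gives the basis. The real form $x^n$ is nonzero for all $x>0$, and it is positive for $x=\omega$. Since the positive forms make up a convex set, it is always positive. The other assertions can be read off from the diagonal expressions.
\end{proof}

In the same basis, $\Lambda_xy=\sum y(v_a,\sj v_a)=\frac12\operatorname{tr}(h_x^{-1}h_y)$ for every complex $2$-form $y$.

\begin{remark}
\label{salient}
Clearly $\hK$ is an open convex cone in $W$. If $x\geq0$, then $|x|_\omega\leq C\Lambda_\omega x$ by lemma \ref{linear}. Pairing with fixed closed forms, we get
$$\|\xi\|\leq C\int_X\xi\wedge\omega^{n-1}$$
for all $\xi$ in the closure of $\hK$. In particular, this closure contains no line.
\end{remark}

The Khovanskii--Teissier inequalities extend to $\hK$, with the proof of Gromov \cite{Gro90}.

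\begin{lemma}
\label{KT}
Let $x,y$ be positive admissible forms, and put $s_j=\int_Xx^j\wedge y^{n-j}$. Then all $s_j$ are positive, and $s_j^2\geq s_{j-1}s_{j+1}$ for $0<j<n$.
\end{lemma}

\begin{proof}
By lemma \ref{linear}, the polynomial $a\mapsto a^n/\omega^n$ on q-real $2$-forms at a point is hyperbolic, and its cone is the cone of positive forms. We use two facts from G\aa rding's theory \cite{Gar59}. The complete polarization of a hyperbolic polynomial is positive on the cone. If some of its arguments are fixed in the cone, the resulting polynomial is hyperbolic with respect to each point of the cone.

The first fact gives $s_j>0$. Put $\Omega=x^{j-1}\wedge y^{n-j-1}$. By the second fact, $t\mapsto(a+ty)^2\wedge\Omega$ has real roots. Hence $a\wedge y\wedge\Omega=0$ implies $a^2\wedge\Omega\leq0$.

The $(n-1,n-1)$-part of $y\wedge\Omega$ is real and closed. It is strictly positive, because $x,y\geq\varepsilon\omega$ for some $\varepsilon>0$. So $v\mapsto\ddb v\wedge y\wedge\Omega$ is a selfadjoint elliptic operator whose kernel consists of the constants. Put $\lambda=s_j/s_{j-1}$. We can then find $v$ such that $a=x-\lambda y+\ddb v$ satisfies $a\wedge y\wedge\Omega=0$. It follows that
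$$0\geq\int_Xa^2\wedge\Omega=s_{j+1}-s_j^2/s_{j-1}.\qedhere$$
\end{proof}

Next we need the analogue of the Aubin--Yau theorem \cite{Aub78, Yau78}.

\begin{lemma}
\label{MA}
Let $x$ be a positive admissible form, let $\mu$ be a smooth positive volume form, and let $\varepsilon>0$. Then there is a smooth real function $u$ such that
$$x+\ddb u>0,\qquad (x+\ddb u)^n=e^{\varepsilon u}\mu.$$
\end{lemma}

We now describe the objects which replace Gauduchon metrics. A \emph{test map} is a smooth real-linear bundle map $\Phi$ from q-real $2$-forms to real $(n,n)$-forms. It is \emph{strictly positive} if, at each point, $\Phi(z)>0$ for all nonzero $z\geq0$. It is \emph{Gauduchon} if $\int_X\Phi(\ddb v)=0$ for all smooth real functions $v$. A q-real $2$-current $T$ is $\geq0$ if $h_T(v,v)$ is a positive measure for every smooth section $v$ of $T_\C$. Lamari's lemma (Lemme 3.3 of \cite{Lam99}) takes the following form.

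\begin{lemma}
\label{lamari}
Let $y$ be a smooth q-real $2$-form. Assume that $\int_X\Phi(y)\geq0$ for every strictly positive Gauduchon test map $\Phi$. Then there is a quasi-plurisubharmonic function $u$ with $y+\ddb u\geq0$.
\end{lemma}

For a quasi-plurisubharmonic (quasi-psh) function $u$, let
$$\nu(u,p)=\lim_{r\to0}\frac{\sup_{B(p,r)}u}{\log r}$$
be its Lelong number at $p$. By Siu's theorem \cite{Siu74}, the set $E_c(u)=\{p\mid\nu(u,p)\geq c\}$ is a nowhere dense analytic subset for each $c>0$. Our last lemma smooths $u$, provided that a good potential is known near such a set.

\begin{lemma}
\label{gluing}
Let $Y$ be a compact complex manifold, possibly disconnected, with a hermitian metric $\omega_Y$. Let $y$ be a smooth q-real $2$-form, and let $u$ be a quasi-psh function with $y+\ddb u\geq2\omega_Y$. Then the following holds for all sufficiently small $c>0$.

Let $\kappa\leq\omega_Y$ be a smooth real $(1,1)$-form, and let $\psi\in C^\infty(Y)$ satisfy $y+\ddb\psi\geq\kappa$ on a neighbourhood $U$ of $E_c(u)$. Then there is $\tilde u\in C^\infty(Y)$ such that $y+\ddb\tilde u\geq\kappa$ on $Y$, and $\tilde u=\psi$ near $E_{5c}(u)$.
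\end{lemma}

\section{The main result}

We begin with the step where the Chiose--Xiao idea is used.

\begin{proposition}
\label{big}
Let $x$ be an admissible form whose class lies in the closure of $\hK$, and assume that $\int_Xx^n>0$. Then there are a constant $\delta>0$ and a quasi-psh function $u$ such that $x+\ddb u\geq\delta\omega$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a strictly positive Gauduchon test map. Put $\mu=\Phi(\omega)$, and normalize $\Phi$ by $\int_X\mu=1$. Fix $t>0$. The class of $x+t\omega$ lies in $\hK$, so it contains a positive admissible form $x_t$. Put $V_t=\int_Xx_t^n$. By lemma \ref{MA}, for each $\varepsilon>0$ we can solve
\begin{equation}
\label{equation}
\tilde x:=x_t+\ddb u_\varepsilon>0,\qquad \tilde x^n=e^{\varepsilon u_\varepsilon}\,\Phi(\omega).
\end{equation}
Integrating gives $e^{\varepsilon\sup u_\varepsilon}\geq V_t$. Hence $v_\varepsilon=u_\varepsilon-\sup u_\varepsilon$ satisfies $\tilde x^n\geq V_te^{\varepsilon v_\varepsilon}\mu$.

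The functions $v_\varepsilon$ are psh with respect to a fixed K\"ahler form, namely the $(1,1)$-part of $x_t$. By the standard $L^1$ bound for normalized quasi-psh functions, $\int_X|v_\varepsilon|\mu$ is bounded independently of $\varepsilon$. So $\int_Xe^{\varepsilon v_\varepsilon/2}\mu\to1$ as $\varepsilon\to0$.

Lemma \ref{linear} gives $\omega\leq(\Lambda_{\tilde x}\omega)\tilde x$. Applying $\Phi$, we get $\mu\leq(\Lambda_{\tilde x}\omega)\Phi(\tilde x)$, and therefore
\begin{equation}
\label{pointwise}
V_te^{\varepsilon v_\varepsilon}\leq\frac{\tilde x^n}{\mu}\leq n\,\frac{\omega\wedge\tilde x^{n-1}}{\mu}\cdot\frac{\Phi(\tilde x)}{\mu}.
\end{equation}
We take square roots, integrate against $\mu$, and use the Cauchy--Schwarz inequality. Since $\tilde x$ is closed and $\Phi$ is Gauduchon, the result is
$$V_t\Big(\int_Xe^{\varepsilon v_\varepsilon/2}\mu\Big)^2\leq n\Big(\int_X\omega\wedge(x+t\omega)^{n-1}\Big)\Big(\int_X\Phi(x+t\omega)\Big).$$
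Letting first $\varepsilon$ and then $t$ tend to zero, we obtain
\begin{equation}
\label{morse}
\int_Xx^n\leq n\Big(\int_X\omega\wedge x^{n-1}\Big)\Big(\int_X\Phi(x)\Big).
\end{equation}
The integral $\int_X\omega\wedge x^{n-1}$ is a limit of positive numbers. It cannot vanish, by (\ref{morse}) applied to $\Phi(z)=z\wedge\omega^{n-1}/\int_X\omega^n$. Put
$$\delta=\frac{\int_Xx^n}{n\int_X\omega\wedge x^{n-1}}.$$
Then (\ref{morse}) says that $\int_X\Phi(x-\delta\omega)\geq0$ for all $\Phi$. We conclude by lemma \ref{lamari}.
\end{proof}

\begin{proof}
(of theorem \ref{cone})
The cone $\hK$ is open and connected. It lies in $\mathcal{P}$, because a positive form restricts to a positive form on the regular part of any subvariety. It remains to show that $\hK$ is closed in $\mathcal{P}$. So let $x$ be an admissible form whose class lies both in $\mathcal{P}$ and in the closure of $\hK$. The case $Z=X$ of the following claim gives $\{x\}\in\hK$.

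\emph{For every closed analytic subset $Z\subset X$, there is $\psi\in C^\infty(X)$ such that $x+\ddb\psi$ is positive on $T_\C$ at every point of $Z$.}

It is enough to get positivity on the complexified Zariski tangent spaces of $Z$. To see this, take local generators $g_{il}$ of the ideal of $Z$ on a finite open cover, and a subordinate partition of unity of the form $(\chi_i^2)$. Put $\rho_Z=\sum\chi_i^2|g_{il}|^2$. At each point of $Z$, the form $\ddb\rho_Z$ is $\geq0$, and its kernel is the complexified Zariski tangent space. By compactness of the unit sphere bundle of $T_\C|_Z$, adding a large multiple of $\rho_Z$ to $\psi$ gives positivity in all directions. In particular, the claim holds if $Z$ is finite.

We now argue by induction on $d=\dim Z\geq1$. Let $\Sigma$ be the set of singular or isolated points of $Z$. By Hironaka's theorem, the union of the positive dimensional components of $Z$ has a resolution $\pi:Y\to Z$ which is a projective morphism and an isomorphism over $Z\setminus\Sigma$. Thus $Y$ is a compact K\"ahler manifold, possibly disconnected, and $\pi^{-1}(\Sigma)$ is nowhere dense.

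On each component $Y_a$ of $Y$, the form $\pi^*x$ is admissible and its class lies in the closure of $\hK(Y_a)$. Its top self-intersection is positive, since $\{x\}\in\mathcal{P}$. By proposition \ref{big}, there are a K\"ahler form $\omega_Y$ and a quasi-psh function $u$ on $Y$ with $\pi^*x+\ddb u\geq3\omega_Y$.

The function $\log\rho_{\pi^{-1}(\Sigma)}$, constructed on $Y$ as above, is quasi-psh (Lemma 2.1 of \cite{DP04}). After adding a small multiple of it to $u$, we have for some $c_0>0$
$$\pi^*x+\ddb u\geq2\omega_Y,\qquad \pi^{-1}(\Sigma)\subset E_{c_0}(u).$$
Choose $c$ as in lemma \ref{gluing}, with $5c\leq c_0$. By the theorems of Siu and Remmert, $Z'=\Sigma\cup\pi(E_c(u))$ is analytic, of dimension less than $d$. The induction hypothesis gives $\psi\in C^\infty(X)$ and $\delta>0$ with $x+\ddb\psi\geq\delta\omega$ near $Z'$. We decrease $\delta$ so that $\kappa:=\delta\pi^*\omega\leq\omega_Y$.

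Lemma \ref{gluing}, applied to $\pi^*\psi$, yields $\tilde u\in C^\infty(Y)$ such that
$$\pi^*x+\ddb\tilde u\geq\delta\pi^*\omega\ \text{ on }Y,\qquad \tilde u=\pi^*\psi\ \text{ near }\pi^{-1}(\Sigma).$$
Thus $\tilde u-\pi^*\psi$ descends to a smooth function with compact support on $Z\setminus\Sigma$. This set is a closed submanifold of $X\setminus\Sigma$, so the function extends to some $g\in C_c^\infty(X\setminus\Sigma)$. The form $x+\ddb(\psi+g)$ is positive at the points of $\Sigma$, and its restriction to $Z\setminus\Sigma$ is positive. By the first step, this proves the claim.
\end{proof}

We turn to the Hodge group. Let $\sD$ be the endomorphism of $H^2(X,\C)$ which acts by $1,0,-1$ on $H^{2,0},H^{1,1},H^{0,2}$. Let $\fg$ be the smallest complex Lie subalgebra of $\operatorname{End}H^2(X,\C)$ which is defined over $\Q$ and contains $\sD$.

The stabilizer of a rational subspace is a Lie algebra defined over $\Q$. So is the annihilator of a rational vector, or of a rational polynomial on a stable rational subspace. By minimality, $\fg$ has the following properties.
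\begin{itemize}
\item It preserves every Hodge substructure $U\subset H^2(X,\Q)$.
\item It kills every rational $(1,1)$-class.
\item It kills every rational polynomial on such a $U$ which is invariant under all $e^{t\sD}$.
\end{itemize}

The algebra $\fg$ is stable under complex conjugation, and under conjugation by $\sC=e^{\pi i\sD}$. Hence it is stable under $A\mapsto\tau A\tau$. Therefore
$$\fg=\fg_W\oplus i\fg_W,\qquad\text{where }\ \fg_W=\{A\in\fg\mid AW\subset W\}.$$
Let $G\subset GL(W)$ be the group generated by $\exp\fg_W$.

\begin{proposition}
\label{group}
$(i)$ The group $G$ preserves $\hK$.\\
$(ii)$ Let $W'\subset W$ be a $G$-stable subspace which meets $\hK$. If the image of $G$ in $\operatorname{End}W'$ is bounded, then $X$ is projective.
\end{proposition}

\begin{proof}
$(i)$ Let $V$ be a subvariety of dimension $d$. The polynomial $\xi\mapsto\int_V\xi^d$ is rational. It is invariant under $e^{t\sD}$, since only the $(d,d)$-part of $\xi^d$ contributes. So $G$ preserves this polynomial, and hence the set $\mathcal{P}$. For $A\in\fg_W$ and $\xi\in\hK$, the path $e^{tA}\xi$ stays in $\mathcal{P}$. By theorem \ref{cone}, it stays in $\hK$.

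$(ii)$ The closure of the image of $G$ is a compact subgroup of $GL(W')$. It preserves the closure of the open convex cone $\hK\cap W'$, hence also the cone itself. Averaging an orbit with respect to the Haar measure, we find a $G$-invariant class $\xi\in\hK$.

Then $\fg_W$ kills $\xi$, and so does $\fg$. The common kernel $F$ of the elements of $\fg$ is defined over $\Q$, and $F\subset\ker\sD=H^{1,1}$. Thus $\xi\in\hK\cap H^{1,1}$ is a K\"ahler class. Rational points are dense in $F\cap H^2(X,\R)$, so there is a rational K\"ahler class near $\xi$. Kodaira's embedding theorem \cite{Kod54} shows that $X$ is projective.
\end{proof}

We will use one more observation. \emph{A polarization $Q$ of a Hodge structure of even weight is positive definite on the real subspace of $\tau$-fixed vectors.} Indeed, $\tau u=u$ means $\bar u=\sC u$, and then for $u\neq0$
\begin{equation}
\label{definite}
Q(u,u)=Q(\sC u,\sC u)=Q(\sC u,\bar u)>0.
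\end{equation}

\begin{proof}
(of theorem \ref{main})
If $X$ is projective, the Lefschetz decomposition for an ample class and the Hodge--Riemann relations give a polarization.

Conversely, let $Q$ be a polarization of $H^{2k}(X,\Q)$. The polynomials
$$\xi\mapsto Q(\xi^k,\xi^k),\qquad \xi\mapsto\int_X\xi^n$$
on $H^2(X,\C)$ are rational and invariant under $e^{t\sD}$. Hence they are $G$-invariant.

Fix a $G$-orbit in $\hK$, let $\xi$ run through it, and put $s_j=\int_X\xi^j\wedge\omega^{n-j}$. The classes $\xi^k$ are fixed by $\tau$, and $Q(\xi^k,\xi^k)$ is constant. By (\ref{definite}) these classes stay bounded, so $s_k$ is bounded. Also $s_n$ is a positive constant. Since the orbit lies in $\hK$, lemma \ref{KT} applies and gives
$$s_k^{\,n-1}\geq s_1^{\,n-k}\,s_n^{\,k-1}.$$
As $k<n$, it follows that $s_1$ is bounded. By remark \ref{salient}, the orbit is bounded.

The cone $\hK$ contains a basis of $W$, so $G$ is bounded in $\operatorname{End}W$. Proposition \ref{group} with $W'=W$ ends the proof.
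\end{proof}

For subvarieties we need a stronger criterion, in which only a quotient of a substructure is polarized. Here $G$ could a priori contain unipotent elements, and the cone is used once more to exclude them.

\begin{proposition}
\label{quotient}
Let $U_0\subset U\subset H^2(X,\Q)$ be Hodge substructures. Assume that $U_0$ consists of $(1,1)$-classes, that $U/U_0$ is polarizable, and that $U\otimes\R$ contains a K\"ahler class. Then $X$ is projective.
\end{proposition}

\begin{proof}
The space $W'=(U\otimes\C)\cap W$ is $G$-stable. The cone $\Gamma=\hK\cap W'$ is nonempty, open in $W'$ and $G$-stable. The group $G$ fixes $W_0=U_0\otimes\R$ pointwise. It also preserves the quadratic form on $U$ pulled back from a polarization of $U/U_0$. By (\ref{definite}), this form is positive definite on $W'/W_0$.

Choose a splitting $W'=W_0\oplus W_1$. The elements of $G$ and their inverses act by matrices
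$$g=\begin{pmatrix}1&b\\0&o\end{pmatrix},\qquad g^{-1}=\begin{pmatrix}1&-bo^{-1}\\0&o^{-1}\end{pmatrix},$$
where $o$ lies in the compact orthogonal group of $W_1$. By proposition \ref{group}, it suffices to show that $b$ is bounded.

Suppose not. Then there are $g_m\in G$ with $\|b_m\|\to\infty$, $b_m/\|b_m\|\to b_\infty\neq0$ and $o_m\to o_\infty$. Let $\xi\in\Gamma$, and let $\xi_1$ be its component in $W_1$. The classes $g_m^{\pm1}\xi/\|b_m\|$ lie in $\Gamma$. Passing to the limit, we get
\begin{equation}
\label{limits}
b_\infty\xi_1\in\overline\Gamma,\qquad -b_\infty o_\infty^{-1}\xi_1\in\overline\Gamma.
\end{equation}
We apply the second relation to $g_l\xi\in\Gamma$, whose component in $W_1$ is $o_l\xi_1$. Letting $l\to\infty$ gives $-b_\infty\xi_1\in\overline\Gamma$. But $\overline\Gamma$ contains no line, by remark \ref{salient}. So $b_\infty\xi_1=0$ for all $\xi$ in the open set $\Gamma$. This contradicts $b_\infty\neq0$.
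\end{proof}

\begin{proof}
(of theorem \ref{subvariety})
Let $\pi:\widetilde Y\to X$ be a resolution of $Y$ which is a projective morphism, and let $L$ be a $\pi$-ample line bundle. Then $\pi^*\{\omega\}+\varepsilon c_1(L)$ is a K\"ahler class for small $\varepsilon>0$. A holomorphic $2$-form $\sigma$ vanishes on the regular part of $Y$ if and only if $\pi^*\sigma=0$, and this is equivalent to $\{\pi^*\sigma\}=0$.

Suppose that $Y$ is algebraic. Then $\widetilde Y$ is K\"ahler and Moishezon, hence projective. So the image of $\pi^*:H^2(X,\Q)\to H^2(\widetilde Y,\Q)$ is polarizable. By the minimality of $N$, we have $N\subset\ker\pi^*$. Hence $\pi^*\mathcal{N}(X)=0$.

Conversely, suppose that $\pi^*\mathcal{N}(X)=0$. Then $\pi^*N$ consists of $(1,1)$-classes. Consider the Hodge substructures
$$U_0=\pi^*N+\Q\,c_1(L),\qquad U=\pi^*H^2(X,\Q)+\Q\,c_1(L)$$
of $H^2(\widetilde Y,\Q)$. The quotient $U/U_0$ is a quotient of $H^2(X,\Q)/N$, so it is polarizable. Moreover $U\otimes\R$ contains a K\"ahler class. By proposition \ref{quotient}, $\widetilde Y$ is projective, and $Y$ is algebraic.
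\end{proof}

It remains to derive the two corollaries.

\begin{proof}
(of corollary \ref{homology})
Points and curves are algebraic, so we may assume $d\geq2$. Choose a basis $\sigma_1,\dots,\sigma_r$ of $\mathcal{N}(X)$, and put
$$\Theta=\sum_j\sigma_j\wedge\bar\sigma_j\wedge\omega^{d-2}.$$
This form is closed. Its restriction to a $d$-dimensional submanifold is nonnegative, and it vanishes exactly where the restrictions of all $\sigma_j$ vanish. By theorem \ref{subvariety}, all components of an effective $d$-cycle $Z$ are algebraic if and only if $\int_Z\Theta=0$. This condition depends only on the homology class of $Z$.
\end{proof}

\begin{proof}
(of corollary \ref{fujiki})
We may assume $\dim X\geq2$. There is a composition of blow-ups with smooth centres $\widetilde X\to X$ such that $\widetilde X$ is K\"ahler. The Hodge structure $H^2(\widetilde X,\Q)$ is the direct sum of $H^2(X,\Q)$ and of the span of the exceptional divisors, which has type $(1,1)$. So one of these two Hodge structures is polarizable if and only if the other is. Now $X$ is Moishezon if and only if $\widetilde X$ is projective, and we apply theorem \ref{main} to $\widetilde X$.
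\end{proof}

\section{Appendix}

\subsection{Lamari's lemma for q-real forms}

As in \cite{Lam99}, the proof rests on the Hahn--Banach theorem.

\begin{proof}
(of lemma \ref{lamari})
Let $\mathcal{D}$ be the space of test maps, and let $\mathcal{E}\subset\mathcal{D}$ be the subspace of Gauduchon ones. Write $\Phi\geq0$ if $\Phi(z)\geq0$ for all $z\geq0$. The map $\Phi_0(z)=z\wedge\omega^{n-1}$ is strictly positive and lies in $\mathcal{E}$. Every $\Phi\in\mathcal{D}$ satisfies
\begin{equation}
\label{unit}
-C\|\Phi\|_{C^0}\Phi_0\leq\Phi\leq C\|\Phi\|_{C^0}\Phi_0.
\end{equation}

The functional $\Phi\mapsto\int_X\Phi(y)$ is nonnegative on the elements $\Phi\geq0$ of $\mathcal{E}$, as one sees by adding $\varepsilon\Phi_0$. By (\ref{unit}) and the Hahn--Banach theorem for positive functionals, it extends from $\mathcal{E}$ to a functional $T$ on $\mathcal{D}$ which is nonnegative on all $\Phi\geq0$. By (\ref{unit}) again, $T$ is continuous for the $C^0$ norm. So $T$ is a q-real $2$-current with $T\geq0$, and $T-y$ vanishes on $\mathcal{E}$.

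In particular $T-y$ vanishes on $\Phi_0$. Hence there is a real distribution $u$ solving the Laplace equation
$$\ddb u\wedge\omega^{n-1}=(T-y)\wedge\omega^{n-1}.$$
The current $R=T-y-\ddb u$ vanishes on $\mathcal{E}$, and on $w\Phi_0$ for every smooth function $w$.

These maps span $\mathcal{D}$. Indeed, given $\Phi$, integration by parts gives $\int_X\Phi(\ddb v)=\int_Xv\,\eta$ for a smooth top degree form $\eta$ with integral zero. If $w$ solves $\ddb w\wedge\omega^{n-1}=\eta$, then $\Phi-w\Phi_0\in\mathcal{E}$.

Therefore $R=0$, that is, $y+\ddb u=T\geq0$. The $(1,1)$-part of $T$ is a positive current, so $u$ is given by a quasi-psh function.
\end{proof}

\subsection{The Pfaffian equation}

We follow the continuity method of \cite{Aub78, Yau78}. The point to check is that their second order estimate survives in the presence of $\sigma$.

\begin{proof}
(of lemma \ref{MA})
Write $x=\alpha+\sigma-\bar\sigma$, so that $\alpha$ is a K\"ahler form. Put $x_u=x+\ddb u$, $\alpha_u=\alpha+\ddb u$ and $f=\log(\mu/x^n)$. We consider the equations
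\begin{equation}
\label{path}
x_u>0,\qquad x_u^n=e^{\varepsilon u+tf}x^n,\qquad 0\leq t\leq1.
\end{equation}
For $t=0$, the function $u=0$ is a solution.

Given a solution $u$, write $\Lambda=\Lambda_{x_u}$ and $Lv=\Lambda(\ddb v)$. Norms without subscript are taken with respect to $h_{x_u}$. For a $2$-form $y$, this means $|y|^2=\sum_{a<b}|y(w_a,w_b)|^2$ in an orthonormal basis $(w_a)$ of $T_\C$. Thus $|y(\cdot,v)|\leq|y||v|$.

For a $(1,0)$-form $\theta$, we have $(i\theta\wedge\bar\theta)(v,\sj v)=|\theta(v)|^2+|\theta(\sj v)|^2$. Hence
\begin{equation}
\label{symbol}
\Lambda(i\theta\wedge\bar\theta)=|\theta|^2.
\end{equation}
So $L$ is elliptic, and the linearization $L-\varepsilon$ is invertible by the maximum principle. The set of $t$ for which (\ref{path}) is solvable is therefore open. To see that it is closed, we prove estimates independent of $t$.

At a maximum point of $u$ we have $x_u\leq x$, and at a minimum point $x_u\geq x$. By lemma \ref{linear}, this gives $\varepsilon|u|\leq\sup|f|$.

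Let $\lambda_1,\dots,\lambda_n>0$ be the eigenvalues of $x_u$ with respect to $\alpha$. By (\ref{path}),
\begin{equation}
\label{product}
C^{-1}\leq\prod\lambda_a\leq C.
\end{equation}
Put
$$S=\Lambda_\alpha x_u=\operatorname{tr}_\alpha\alpha_u=\sum\lambda_a,\qquad P=\Lambda\alpha=\sum\lambda_a^{-1}.$$
Then $S\geq C^{-1}$ and $SP\geq n^2$.

Let $\nabla$ be the Levi-Civita connection of $\alpha$. At a given point, take normal coordinates with $\alpha_u=i\sum a_{k\bar l}\,dz^k\wedge d\bar z^l$, and put $\Delta=\sum\nabla_{\bar k}\nabla_k$. The function
$$F:=\log\frac{x_u^n}{\alpha^n}=\frac12\log\det(h_\alpha^{-1}h_{x_u})$$
is the sum of $\varepsilon u$ and a function with bounded derivatives. Since $\Delta u=S-n>-n$, we have $\Delta F\geq-C$.

The map $\sj$ is parallel. The sesquilinear forms attached to $\nabla_kx_u$ and $\nabla_{\bar k}x_u$ are adjoint to each other, and their squared Hilbert--Schmidt norm is $2|\nabla_kx_u|^2$. Differentiating the logarithm of the determinant twice, we get
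$$\Delta F=\Lambda(\Delta x_u)-\sum_k|\nabla_kx_u|^2.$$
Since $\alpha_u$ is closed and positive, commuting derivatives gives $\Delta x_u=\ddb S+E$ with $|E|_\alpha\leq CS$. Here $E$ consists of curvature terms linear in $\alpha_u$ and of the fixed form $\Delta(\sigma-\bar\sigma)$. Moreover $|\Lambda E|\leq C|E|_\alpha P$. Therefore
\begin{equation}
\label{laplace}
LS\geq\sum_k|\nabla_kx_u|^2-CSP.
\end{equation}

Next we claim that, for all $w\in T_\C$,
\begin{equation}
\label{gradient}
i\,\partial S(w)=\sum_k(\nabla_kx_u)(w,\partial/\partial\bar z^k).
\end{equation}
For $w=\partial/\partial z^l$, this is the identity $\nabla_ka_{l\bar k}=\nabla_la_{k\bar k}$. For $w=\partial/\partial\bar z^l$, both sides vanish, because $\nabla_k\bar\sigma=0$ for the holomorphic form $\sigma$.

We have $\sum|\partial/\partial\bar z^k|^2=\sum a_{k\bar k}=S$. So (\ref{gradient}) and the Cauchy--Schwarz inequality give $|\partial S|^2\leq S\sum|\nabla_kx_u|^2$. Together with (\ref{symbol}) and (\ref{laplace}), this yields
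$$L\log S=\frac{LS}{S}-\frac{|\partial S|^2}{S^2}\geq-CP.$$
On the other hand $x\geq C^{-1}\alpha$, so $Lu=n-\Lambda x\leq n-C^{-1}P$. For a large constant $A$, we obtain
$$L(\log S-Au)\geq P-An.$$
At a maximum point of $\log S-Au$ we have $P\leq An$, and then $S\leq C$ by (\ref{product}). As $u$ is bounded, $S\leq C$ everywhere. Using (\ref{product}) again, we conclude that
$$C^{-1}\alpha\leq x_u\leq C\alpha.$$
The bound on $\Delta u$ also bounds $u$ in $C^1$.

For the $C^{2,\gamma}$ estimate we pass to a real uniformly elliptic equation, in the spirit of \cite{Wan12, TWWY15}. In a coordinate ball, let $H(z)=H_0(z)+\ell(D^2u)$ be the matrix of $h_{x_u}$. Here $H_0$ is fixed and smooth, and $\ell$ is the constant linear map induced by the complex Hessian. The function $\log\det H(z)$ is uniformly Lipschitz by (\ref{path}). Moreover
$$\log\det H=\min_B\big(\operatorname{tr}(BH)-\log\det B-2n\big),$$
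where $B$ runs through a fixed compact set of positive hermitian matrices which contains all $H(z)^{-1}$. Hence $u$ solves
$$\min_B\big(\operatorname{tr}(B\,\ell(D^2u))+g_B(z)\big)=0,$$
with functions $g_B$ which are uniformly bounded and uniformly Lipschitz. This operator is concave and uniformly elliptic in the real Hessian. For such equations, the Evans--Krylov--Caffarelli estimate (Theorems 6.6 and 8.1 of \cite{CC95}) bounds $u$ in $C^{2,\gamma}$ on a smaller ball, for some $\gamma>0$. Schauder theory then bounds all derivatives. So (\ref{path}) is solvable for $t=1$.
\end{proof}

\subsection{The gluing lemma}

The argument is modelled on \cite{BK07, Che21}.

\begin{proof}
(of lemma \ref{gluing})
Choose finitely many charts $z_i$, defined on $\{|z_i|<3\}$, such that the balls $B_i'=\{|z_i|<1/2\}$ cover $Y$. Put $B_i=\{|z_i|<1\}$. We can arrange that each $u+K|z_i|^2$ is psh for some constant $K>0$, and that $u\leq-K-1$.

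Let $u_{i,r}$ be the convolution of $u$ in the chart $z_i$ with a standard kernel of radius $r$. The semipositive forms make up a convex cone which is constant in the chart, and $y,\omega_Y$ are continuous. So for small $r$ we have $y+\ddb u_{i,r}\geq\frac32\omega_Y$ on $\overline B_i$. Fix $\eta>0$ with $\eta\,\ddb|z_i|^2\leq\frac12\omega_Y$ on each $\overline B_i$. Then the functions $w_i=u_{i,r}-\eta|z_i|^2$ satisfy
\begin{equation}
\label{local}
y+\ddb w_i\geq\omega_Y\geq\kappa\quad\text{on }\overline B_i.
\end{equation}

Let $m_r(p)$ be the supremum of $u$ on the geodesic ball of radius $r$ about $p$, and put $\nu_r(p)=m_r(p)/\log r>0$. We first show that, for a constant $C_1$ and all small $r$,
\begin{equation}
\label{compare}
|u_{i,r}-m_r|\leq C_1\nu_r\quad\text{on }\overline B_i.
\end{equation}
Fix $p\in\overline B_i$. The function $\phi=u+K|z_i-z_i(p)|^2$ is psh, and it is negative on the Euclidean unit ball about $p$. Its supremum $M(s)$ on the Euclidean ball of radius $s$ about $p$ is increasing and convex in $\log s$. For a uniform constant $a\geq3$, we have
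$$M(r/a)-Kr^2\leq m_r(p)\leq M(ar).$$
By convexity and $M(1)\leq0$,
$$M(ar)-M(r/a)\leq\frac{2\log a}{|\log(ar)|}\,|M(ar)|\leq C\nu_r(p).$$

Choose $p'$ within Euclidean distance $r/a$ of $p$ such that $\phi(p')=M(r/a)$. The function $M(ar)-\phi$ is nonnegative and superharmonic on the ball of radius $2r$ about $p'$. This ball contains the ball of radius $r$ about $p$. By the mean value inequality, the convolution $\phi_r$ satisfies
$$0\leq M(ar)-\phi_r(p)\leq C\big(M(ar)-M(r/a)\big).$$
Since $|\phi_r(p)-u_{i,r}(p)|\leq Kr^2$ and $r^2\leq\nu_r(p)$, we get (\ref{compare}).

Now let $0<c\leq\eta/(32C_1)$. We may assume that $U$ is open. For all small $r$,
\begin{equation}
\label{lelong}
\nu_r\leq2c\ \text{ on }Y\setminus U,\qquad \nu_r>4c\ \text{ on }E_{5c}(u).
\end{equation}
Indeed, the slopes of $M$ with respect to $\log s$ decrease to $\nu(u,p)$ as $s\to0$. On $E_{5c}(u)$ this gives $m_r\leq5c\log r+C$. If $p\notin U$, then the slope between $s$ and $2s$ is less than $c$ for some fixed $s$. By continuity, the same holds at all nearby points. So $m_r\geq c\log r-C$ near $p$, by convexity. Since $Y\setminus U$ is compact, (\ref{lelong}) follows.

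Put $w_0=\psi+3c\log r$ on $\overline U$. For small $r$, we compare the functions $w_0,w_1,\dots$ at a point $p$ in three situations. The constants $C$ below do not depend on $r$.

\begin{itemize}
\item Suppose $p\in\partial B_i$ and $\nu_r(p)\leq4c$. Choose $j$ with $p\in B_j'$. By (\ref{compare}), we have $|u_{i,r}-u_{j,r}|\leq8C_1c\leq\eta/4$ at $p$. Hence $w_j(p)-w_i(p)\geq\eta/2$.

\item Suppose $p\in\overline B_i$ and $\nu_r(p)>4c$. Then $p\in U$ by (\ref{lelong}), and $w_i(p)\leq4c(\log r+C_1)$ by (\ref{compare}). Hence $w_0(p)-w_i(p)\geq c|\log r|-C$.

\item Suppose $p\in\partial U$. Choose $j$ with $p\in B_j'$. By (\ref{compare}) and (\ref{lelong}), we have $w_j(p)\geq2c(\log r-C_1)-\eta$. Hence $w_j(p)-w_0(p)\geq c|\log r|-C$.
\end{itemize}

Fix $r$ so small that $c|\log r|-C\geq\eta/2$ as well. Then, at each boundary point of its domain, each of our functions is smaller by at least $\eta/2$ than another one defined near that point. So their regularized maximum $w$ with parameter $\eta/8$ is smooth on $Y$ (ref. \cite{Dem12}, Lemma I.5.18 and Corollary I.5.19).

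At each point, $\ddb w$ dominates a convex combination of the forms $\ddb w_i$, $i\geq0$, whose open domains contain the point. By (\ref{local}) and the assumption on $\psi$, it follows that $y+\ddb w\geq\kappa$. By (\ref{lelong}) and the second situation above, $w=w_0$ near $E_{5c}(u)$. The function $\tilde u=w-3c\log r$ has the required properties.
\end{proof}

\end{document}
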